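\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\Ab{\mathbb{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\XX{\mathcal{X}}
\newcommand\cA{\mathcal{A}}
\newcommand\TT{\mathbf{T}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\rhobar{\overline{\rho}}
\newcommand\Qpbar{\overline{\QQ}_p}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
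\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{hypothese}[theor]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rema}[theor]{Remark}

\begin{document}
\title{Density of automorphic points with no condition at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a prime $p$, an integer $n\geq2$ and a CM field $E$, with complex conjugation $c$ and totally real subfield $F$ of degree $d$. Let $S$ be a finite set of finite places of $F$, containing those which divide $p$ or ramify in $E$. Consider a continuous semisimple representation
\[ \rhobar:G_{E,S}\longrightarrow\GL_n(k),\qquad \rhobar^\vee\simeq\rhobar^c\otimes\eps^{n-1},\]
where $k$ is a finite field of characteristic $p$ and $\eps$ is the cyclotomic character. The pseudodeformations of $\rhobar$ with the same polarization are parametrized by a complete local ring $R$, with rigid generic fiber $\XX$. We call a point of $\XX$ \emph{automorphic} if it is attached to a regular algebraic, conjugate self-dual, cuspidal (RACSDC) representation of $\GL_n(\Ab_E)$. Put
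\[ D=d\,\frac{n(n+1)}2,\qquad D^-=d\,\frac{n(n-1)}2 .\]

Hernandez and Schraen \cite[Thm.~1.2]{HS} proved that, for modular $\rhobar$, the Zariski closure of the automorphic points contains a non-empty union of $D$-dimensional irreducible components of $\XX$, provided the places of $F$ above $p$ are unramified and split in $E$. Two questions remain: are the conditions on $p$ needed, and which components occur? Our first result answers the first question. As in \cite{HS}, Zariski closures in $\XX$ are rigid analytic, so that density in $\XX$ is stronger than density in $\Spec R[1/p]$.

\begin{theor}\label{thr:A}
For all $p$, $E$, $n$, $S$ and $\rhobar$, the Zariski closure of the set of automorphic points is a union of irreducible components of $\XX$, each of dimension $D$.

Unless $n\equiv2\pmod 4$ and $d$ is odd, the closure is unchanged if one keeps only the automorphic points which are crystalline at all $p$-adic places unramified in $E/F$.
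\end{theor}

In particular $p$ may be $2$, inert or wildly ramified. We answer the second question under the usual hypotheses of automorphy lifting theorems.

\begin{hypothese}\label{hyp}\leavevmode
\begin{enumerate}
\item $p\nmid 2n$, $\zeta_p\notin E$, and $\rhobar(G_{E(\zeta_p)})$ is adequate in the sense of \cite{Th12}.
\item Either (a) $\rhobar$ is the reduction of $\rho_{\Pi_0}$, where $\Pi_0$ is RACSDC and $\rho_{\Pi_0}$ is potentially diagonalizable above $p$; or (b) $\XX$ has an automorphic point and the local lifting rings at the places of $S$ prime to $p$ are geometrically irreducible.
\end{enumerate}
\end{hypothese}

\begin{theor}\label{thr:B}
Under Hypothesis \ref{hyp}, the automorphic points are Zariski dense in the whole of $\XX$.
\end{theor}

\begin{cor}\label{cor:RT}
Under Hypothesis \ref{hyp}, $R$ is a reduced, $p$-torsion free complete intersection of dimension $1+D$. It is isomorphic to the completed Hecke algebra at $\rhobar$ of a definite unitary group.
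\end{cor}

\begin{rema}
A polarization character $\chi$ as in \cite{HS} can be allowed, by twisting \cite[Lem.~5.5]{HS}. We do not prove that every component is automorphic when Hypothesis \ref{hyp} fails. Chenevier's density conjecture (see \cite{Che11} and \cite[Conj.~1.1]{HMS}) is therefore obtained here only under that hypothesis.
\end{rema}

We recall the earlier results. Gouv\^ea and Mazur \cite{GM} introduced the infinite fern to treat unobstructed two-dimensional representations of $G_\QQ$, and B\"ockle \cite{Bo} dealt with many obstructed ones. For residually reducible representations of rank two see \cite{Deo,Zh}. In the polarized setting, the closure of the fern was shown to be a union of components by Chenevier \cite{Che11} for $n=3$, by Hellmann, Margerin and Schraen \cite{HMS} under Taylor--Wiles hypotheses, and then in \cite{HS}. These three papers assume that the $p$-adic places split in $E$. Density in all of $\XX$ is deduced in \cite[Cor.~1.7]{HS} from work of Allen \cite{All19}. It requires $p$ to be unramified and split, and $H^0(G_{F_v},\ad\rhobar(1))=0$ for $v\mid p$, that is, smooth local deformation rings. Theorem \ref{thr:B} needs none of these three conditions. Gee and Newton \cite{GN} showed that such results are related to a conjectural bound for the Gelfand--Kirillov dimension of mod $p$ cohomology, established for $\GL_2$ in generic unramified cases in \cite{BHHMS}.

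At a non-split place there are too few refinements for the tangent spaces of the fern to span. We therefore use no eigenvariety. To prove Theorem \ref{thr:A} we fix a definite unitary group and a level, consider the forms of weight at most $N$, and show the following.
\begin{enumerate}
\item Every component of the closure carries a positive proportion of these forms (section \ref{sect:forms}).
\item Almost all these forms have irreducible Galois representations (section \ref{sect:image}). At such points $\XX$ has dimension at most $D$, by a theorem of Thorne \cite{Th22}. This way of bounding the dimension is that of \cite{All16,HS}.
\item About $N^D$ automorphic points cannot lie on a subspace of dimension less than $D$. If they did, a non-zero determinant of Hecke eigenvalues would be too divisible by $p$ for its archimedean size (section \ref{sect:count}).
\end{enumerate}
The third step adapts the determinant method of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}, and uses Rankin--Selberg orthogonality as in \cite{DK}. When $n\equiv2\pmod4$ and $d$ is odd, a RACSDC representation need not descend to a definite group. The appendix handles this case by evaluating holomorphic forms at supersingular points, an idea of Serre \cite{Se96} developed by Ghitza \cite{Gh} and Howe \cite{Ho}.

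For Theorem \ref{thr:B} we prove the Gelfand--Kirillov bound that we need (section \ref{sect:local}) and then patch (section \ref{sect:global}). The idea of obtaining equations modulo $p$ from the symbols of Casimir operators at a sequence of radii is due to Sorgdrager \cite{So}, who used it for Banach representations of $\GL_2$ and of quaternion units. We apply it to infinitesimal characters in families, in the sense of \cite{DPS}. The resulting variety is bounded in section \ref{sect:nilp} by an isotropy argument modelled on Laumon's \cite{Lau}.

\section{A lemma on nilpotent matrices}\label{sect:nilp}

The goal of this section is Proposition \ref{prop:chain}. Let $\Bbbk$ be an algebraically closed field of characteristic $p>2$, and let $\sigma$ be an automorphism of $\GL_{n/\Bbbk}$ with $\sigma^2=1$, possibly trivial. Write $\fh=\mathfrak{gl}_n=\fh_0\oplus\fh_1$ for the eigenspaces of $\sigma$, with indices read modulo $2$. They are orthogonal for the trace form. We keep this notation after extending scalars to a field $\kappa$.

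For a matrix $z$, the space $[\fh,z]$ has dimension at most $n^2-n$. It carries the symplectic form $\omega_z([a,z],u)=\tr(au)$. If $x\in\fh_0$, the subspace $[\fh_0,x]$ is symplectic as well. We denote its dimension by $o(x)$.

\begin{lemma}\label{lem:form}
Let $\kappa/\kappa_0$ be a field extension and let $z\in M_n(\kappa)$ be nilpotent. Call $g\in\GL_n(\kappa)$ \emph{adapted} if $g^{-1}zg$ is strictly upper triangular. Then
\[\theta(z)=\tr(z\,dg\,g^{-1})\in\Omega_{\kappa/\kappa_0}\]
does not depend on the adapted $g$. For derivations $\partial_1,\partial_2$ of $\kappa/\kappa_0$ we have $\partial_iz\in[\fh,z]$ and $(d\theta(z))(\partial_1,\partial_2)=-\omega_z(\partial_1z,\partial_2z)$.
\end{lemma}

\begin{proof}
If $g$ is adapted and $b$ is upper triangular, then $gb$ is adapted and gives the same form, since $\tr(g^{-1}zg\cdot db\,b^{-1})=0$. Multiplying $g$ on the right by a permutation matrix does not change $dg\,g^{-1}$. The first claim now follows from the Bruhat decomposition.

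Choose $g$ with $g^{-1}zg$ in Jordan form and set $a_i=\partial_ig\,g^{-1}$. Then $\partial_iz=[a_i,z]$, and
\[(d\theta(z))(\partial_1,\partial_2)=\tr([a_1,z]a_2)-\tr([a_2,z]a_1)+\tr(z[a_1,a_2])=-\tr(a_1[a_2,z]).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $\kappa/\Bbbk$ be a field extension. Let $x,x'\in\fh_0$ and $y\in\fh_1$ have entries in $\kappa$, and suppose that $z(s)=x+sy+s^2x'$ is nilpotent in $M_n(\kappa[s])$. As $\partial$ runs over the derivations of $\kappa/\Bbbk$ with $\partial x'=0$, the pairs $(\partial x,\partial y)$ form a $\kappa$-vector space of dimension at most $\frac12\bigl(n^2-n+o(x)-o(x')\bigr)$.
\end{lemma}

\begin{proof}
Let $\Theta(s)=\theta(z(s))$, formed for the extension $\kappa(s)/\Bbbk(s)$. As $\kappa[s]$ is principal, there is an adapted matrix in $\GL_n(\kappa[s])$. Hence $\Theta\in\Omega_{\kappa/\Bbbk}[s]$, and $\Theta(s_0)=\theta(z(s_0))$ for $s_0\in\Bbbk$. The same argument for $s^{-2}z(s)$ over $\kappa[s^{-1}]$ shows that $\Theta$ has degree at most $2$, and that the coefficient of $s^2$ is $\theta(x')$.

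The automorphism $\sigma$ is defined over $\Bbbk$, preserves the trace form and permutes the Borel subalgebras, so $\theta\circ\sigma=\theta$. Since $\sigma z(s)=z(-s)$, the polynomial $\Theta$ is even. With $z=z(1)$ we get $\theta(z)=\theta(x)+\theta(x')$.

Give $[\fh_0,x]\oplus[\fh_0,x']\oplus[\fh,z]$ the symplectic form $\omega_x+\omega_{x'}-\omega_z$. By Lemma \ref{lem:form}, the vectors $(\partial x,\partial x',\partial z)$, for all derivations $\partial$, form an isotropic subspace. For $a\in\fh_0$, the vector $([a,x],[a,x'],[a,z])$ is orthogonal to every vector $(u,u',u+v+u')$ with $v\in\fh_1$, because $\tr(av)=0$. Both kinds of vectors have this last shape, so together they span an isotropic subspace. This subspace has dimension at most $\frac12(o(x)+o(x')+n^2-n)$ and projects onto $[\fh_0,x']$. The space in the statement embeds in the kernel of that projection.
\end{proof}

\begin{prop}\label{prop:chain}
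Let $\kappa/\Bbbk$ be generated by the entries of matrices $x_m\in\fh_m$, $0\leq m\leq2l$. Assume that $x_{2i}+sx_{2i+1}+s^2x_{2i+2}$ is nilpotent for $0\leq i<l$, that $x_{2l}$ has entries in $\kappa^p$, and that $o(x_{2l})=o(x_0)$. Then $\kappa$ has transcendence degree at most $l\,n(n-1)/2$.
\end{prop}

\begin{proof}
Let $\mathcal D_i$ be the space of derivations of $\kappa/\Bbbk$ killing $x_m$ for all $m\geq2i$. Then $\mathcal D_0=0$. The space $\mathcal D_l$ contains all derivations, so its dimension is the transcendence degree. Lemma \ref{lem:pencil} bounds $\dim\mathcal D_{i+1}/\mathcal D_i$, and the terms $o(x_{2i})$ cancel in the sum.
\end{proof}

\section{Local Iwasawa modules}\label{sect:local}

From now on $L/\QQ_p$ is a large enough finite extension, with integers $\OO$, uniformizer $\varpi$ and residue field $k$, and $\val(p)=1$. In this section $p$ is odd and $\Bbbk=\overline k$. For each $v\mid p$ we fix a form $G_v$ of $\GL_n$ over $F_v$ of one of three kinds: $\GL_n$, $\GL_{n/2}$ of a quaternion algebra, or the unitary group of a hermitian form. Let $\fg=\bigoplus_v\fg_v$ be the $\QQ_p$-Lie algebra of $\prod_vG_v(F_v)$. It has dimension $dn^2$.

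We first choose coordinates. Fix $v$. Let $e$ be the ramification index of $F_v$ and $\FF_q$ its residue field, with $q=p^f$. Let $F'\subset L$ be the biquadratic extension of $F_v$, and $\pi\in F'$ a square root of a uniformizer of $F_v$.

There is an isomorphism $G_{v,F'}\simeq\GL_n$ for which the descent datum extends to $\GL_{n/\OO_{F'}}$. For a quaternion division algebra with generators $\mathbf i,\mathbf j$, where $\mathbf i^2$ is a unit and $\mathbf j^2=\pi^2$, use the order generated by $\mathbf i$ and $\mathbf j/\pi$, which is $M_2(\OO_{F'})$. For a diagonal hermitian form, rescale the basis by square roots of the coefficients. The inertia group of $F'/F_v$ acts on the special fiber by an involution $\sigma$, to which section \ref{sect:nilp} applies.

Put $\fg_v^j=\fg_v\cap\pi^jM_n(\OO_{F'})$. As $[F':F_v]$ is prime to $p$, division by $\pi^j$ followed by reduction identifies $\fg_v^j/\fg_v^{j+1}$ with an $\FF_q$-form of $\fh_j$. For even $j$ this form is a Lie algebra. For $0\leq j<2e$, choose $Z_{j,a}\in\fg_v^j$ whose images $z_{j,a}\in\fh_j$ are an $\FF_p$-basis of this form. The $Z_{j,a}$ are a $\QQ_p$-basis of $\fg_v$. Let $(Y_{j,a})$ be the dual basis for $\Tr_{F_v/\QQ_p}\tr(XY)$, multiplied by a large power of $p$.

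Choose $\nu:\ZZ\to\QQ_{>0}$ such that
\[\nu(m+2e)=p\,\nu(m),\qquad 2\nu(2i+1)=\nu(2i)+\nu(2i+2),\qquad\nu(-2e)\geq1,\]
and such that $\nu(2i+2)-\nu(2i)$ is positive and strictly increasing in $i$. It suffices to take $\nu(2i)$ close to $2p^{1+i/e}$ for $0\leq i<e$. Give $Y_{j,a}$ the weight $\nu(-j)$.

Now let $v$ vary and write $(Y_i)$ for the resulting basis of $\fg$, with weights $\nu_i$. If the power of $p$ is large enough, $K_p=\exp(\bigoplus\ZZ_pY_i)$ is a uniform group, as small as we wish. Moreover $\exp(\sum y_iY_i)\mapsto\min(\nu_i+\val y_i)$ is a $p$-valuation on $K_p$ with abelian graded Lie algebra. Set $\Lambda=\OO[[K_p]]$ and $b_i=[\exp Y_i]-1$. In the distribution algebra $\mathcal D(K_p,L)$ of \cite{ST} we have $Y_i=\log(1+b_i)$.

By Lazard's theorem \cite[\S28]{Sch}, giving $b_i$ the degree $\nu_i$ filters $\Lambda/\varpi$, with graded ring $k[b]$. The \emph{dimension} of a finitely generated $\Lambda/\varpi$-module is the Krull dimension of its graded module. It equals $dn^2$ minus the grade.

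Let $A=\Lambda[[t_1,\dots,t_m]]$, with the $t_i$ central. For rational numbers $\eta>0$ and $0<\delta\leq1$, put
\[ w\Bigl(\sum c_{\alpha\beta}t^\alpha b^\beta\Bigr)=\min\bigl(\val c_{\alpha\beta}+\eta|\alpha|+\delta|\beta|_\nu\bigr),\qquad|\beta|_\nu=\sum\nu_i\beta_i.\]
We have $w(b^\beta b^{\beta'}-b^{\beta+\beta'})>w(b^{\beta+\beta'})$. For $\delta=1$ this is Lazard's theorem. The general case follows, because $\val c+\delta|\beta|_\nu\geq\delta(\val c+|\beta|_\nu)$ for $c\in\OO$. So $w$ is a valuation and $\gr_wA=k[\epsilon,t,b]$, where $\epsilon$ is the symbol of $\varpi$.

For $0\neq\bar u\in(A/\varpi)^h$, let $\ini(\bar u)\in k[t,b]^h$ be the sum of the terms for which $(|\alpha|,|\beta|_\nu)$ is lexicographically minimal. The next lemma is a variant with parameters of a torsion-freeness statement of \cite{ST,So}.

\begin{lemma}\label{lem:initial}
Let $J\subset A^h$ be a submodule with $A^h/J$ flat over $\OO$. Let $I\subset k[t,b]^h$ be the submodule spanned by the $\ini(\bar u)$, $u\in J$. If $\eta$ is small enough, then $\gr_wJ=I[\epsilon]$ for all $\delta$ small enough in terms of $\eta$.
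\end{lemma}

\begin{proof}
Choose finitely many $u_i\in J$ such that the $\ini(\bar u_i)$ generate $I$, and let $(a_i,a_i')$ be their bidegrees. If $\eta(a_i+1)<\val\varpi$ and $\delta a_i'<\eta$, the $w$-symbol of $u_i$ is $\ini(\bar u_i)$. Thus $I[\epsilon]\subset\gr_wJ$.

Choose a set $B$ of monomial vectors which is a basis of a complement of $I$ in $k[t,b]^h$. Let $Q\subset A^h$ be its closed $\OO$-span. Then $Q\cap J=0$. Indeed, a non-zero element could be divided by a power of $\varpi$ inside $Q\cap J$ until its reduction is non-zero, and its initial form would lie in $kB\cap I=0$.

Let $0\neq u\in J$. Since $\gr_wA^h=I[\epsilon]\oplus k[\epsilon]B$ and $J$ is closed, successive approximation gives $u=u'+u''$ with $u'\in J$, $u''\in Q$ and $w(u')\geq w(u)$, the part of $u'$ of degree $w(u)$ lying in $I[\epsilon]$. Then $u''\in Q\cap J=0$, so the symbol of $u$ is in $I[\epsilon]$.
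\end{proof}

\begin{theor}\label{thr:GK}
Let $M$ be a finite free $\Lambda$-module with commuting, topologically nilpotent endomorphisms $\tau_1,\dots,\tau_m$. Assume that each element of the center of $U(\fg\otimes L)$ acts on $\mathcal D(K_p,L)\otimes_\Lambda M$ as $\phi(\tau_1,\dots,\tau_m)$, for some power series $\phi$ converging on the open unit polydisc. Then $\overline M=M/(\varpi,\tau_1,\dots,\tau_m)M$ has dimension at most $D^-$.
\end{theor}

\begin{proof}
Let $t_i$ act by $\tau_i$. A basis of $M$ gives $M=A^h/J$. Let $I$ and $\eta$ be as in Lemma \ref{lem:initial}. By the definition of $\ini$, we have $\gr\overline M=k[t,b]^h/(I,t)$.

Fix $v$ and consider the matrix $\mathbf X=\sum_{j,a}Z_{j,a}\otimes Y_{j,a}\in M_n(L)\otimes\fg_v$. It is a projection of the Casimir tensor, up to a scalar, so it is $\fg$-invariant. For $1\leq r\leq n$ let $P_r$ be the coefficient of degree $r$ of the characteristic polynomial. The symmetrization $C_r$ of $P_r(\mathbf X)$ is central, so it acts as some $\phi_r(\tau)$.

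Let $\mathbf e$ be a basis vector of $A^h$. The elements $t^\alpha\mathbf e-\tau^\alpha\mathbf e$ lie in $J$, and their valuations grow at least linearly with $|\alpha|$. Hence $(C_r-\phi_r(t))\mathbf e$ is a $w$-adic limit of elements of $J[1/p]$. For small $\delta$ its symbol therefore lies in $I[\epsilon^{\pm1}]$.

We compute this symbol. Write each integer $m>-2e$ as $2el-j$ with $l\geq0$ and $0\leq j<2e$. With $u_0\in\FF_q^\times$ the reduction of $\pi^{2e}/p$, put
\[x_m=u_0^{\,l}\sum_az_{j,a}\,b_{j,a}^{p^l}\in\fh_m\otimes k[b].\]
Expand each $Y_{j,a}$ as $\log(1+b_{j,a})$. The terms $Z_{j,a}b_{j,a}^{p^l}/p^l$ of $\mathbf X$ have valuation $\delta\nu(m)-m/2e$. Their sum over $a$ has symbol $s^mx_m$, where $s$ is the symbol of $\pi^{-1}$. A term of exponent $p^ll'$, with $l'>1$ prime to $p$, has larger valuation than the term of exponent $p^l$.

For large $i$, take $\delta^{-1}=e(\nu(2i+2)-\nu(2i))$. The convex function $m\mapsto\delta\nu(m)-m/2e$ attains its minimum $\mu$ exactly at $2i$, $2i+1$ and $2i+2$. As $i\to\infty$ we have $\delta\to0$ and $\mu\to-\infty$. Reordering the factors of $C_r$ only introduces fixed elements of $U(\fg_v\otimes L)$ of degree less than $r$, whose valuation is at least $(r-1)\mu-O(1)$. Also $w(\phi_r(t))$ is independent of $i$. So for large $i$ we have $w(C_r-\phi_r(t))\geq r\mu$, and the part of degree $r\mu$ is
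\[s^{2ir}P_r(x_{2i}+sx_{2i+1}+s^2x_{2i+2}).\]
Here $s$ is a constant times a negative power of $\epsilon$. It follows that every coefficient of this polynomial in $s$ kills $k[t,b]^h/I$, and hence kills $\gr\overline M$.

Specialize the $b_i$ to the generic point of a component of the support of $\Bbbk\otimes\gr\overline M$. The matrices $x_{2i}+sx_{2i+1}+s^2x_{2i+2}$ become nilpotent for all large $i$. Fix a large even $m_0$, and let $\kappa_v$ be generated over $\Bbbk$ by the entries of the $x_m$ with $m_0\leq m<m_0+2ef$.

Use coordinates on $\fh_j$ coming from its $\FF_q$-form. Those of $x_{2el-j}$ are $p^l$-th powers of linear forms in the $b_{j,a}$. For $f$ consecutive values of $l$ these linear forms make up a basis, because $\FF_q\otimes_{\FF_p}\Bbbk\simeq\Bbbk^f$. So all the $b_{j,a}$ are algebraic over $\kappa_v$. The coordinates of $x_{m_0+2ef}$ are, up to a common scalar, the $q$-th powers of those of $x_{m_0}$. Hence $x_{m_0+2ef}$ has entries in $\kappa_v^p$, and $o(x_{m_0+2ef})=o(x_{m_0})$. By Proposition \ref{prop:chain}, $\kappa_v$ has transcendence degree at most $ef\,n(n-1)/2$. Summing over $v$ gives the theorem.
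\end{proof}

\section{Deformation spaces}\label{sect:def}

Until section \ref{sect:global}, $p$ is arbitrary. Fix $\Qpbar\simeq\CC$. The $\OO$-algebra $R$ represents the continuous determinants of $G_{E,S}$, in the sense of \cite{Che14}, which lift that of $\rhobar$ and satisfy the same polarization identity \cite[Def.~5.3]{HS}. The irreducible components of $\XX$ correspond to those of $\Spec R[1/p]$ \cite[Thm.~2.3.1]{Con}. In particular there are finitely many.

Let $\Pi$ be RACSDC. Its local components are tempered. For every prime $\ell$, its $\ell$-adic representations are de Rham with distinct Hodge--Tate weights, and satisfy local-global compatibility at all finite places \cite{CH,Car1,Car2}. We write $\rho_\Pi$ for the $p$-adic one.

\begin{prop}\label{prop:tangent}
Let $x\in\XX$ be the point attached to $\Pi$. If $\rho_\Pi$ is irreducible on $G_{E(\zeta_{p^\infty})}$, then $\dim T_x\XX\leq D$.
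\end{prop}

\begin{proof}
The polarization extends $V=\ad\rho_\Pi$ to $G_{F,S}$, and $T_x\XX=H^1(G_{F,S},V)$ because $\rho_\Pi$ is irreducible \cite[\S4]{Che14}. The main theorem of \cite{Th22} states that $H^1_f(F,V)=0$ under our assumption. So $T_x\XX$ embeds in $\bigoplus_{v\in S}H^1(F_v,V)/H^1_f(F_v,V)$.

The components of $\Pi$ are generic, so $H^0(F_v,V(1))=0$ for all $v\in S$ \cite[\S1]{All16}. By duality $H^2(F_v,V)=0$. The Euler characteristic formula and the Bloch--Kato formula for $\dim H^1_f$ show that the summand at $v$ vanishes if $v\nmid p$, and has dimension $[F_v:\QQ_p](n^2-\frac{n(n-1)}2)$ if $v\mid p$.
\end{proof}

\section{Polynomial automorphic forms}\label{sect:forms}

Let $G/F$ be the unitary group of a central simple $E$-algebra of degree $n$ with an involution of the second kind. We assume that $G$ is compact at infinity and unramified outside $S$. A \emph{level} is a compact open subgroup $K=K^pK_p=\prod K_v$, equal outside $S$ to a fixed product of hyperspecial subgroups. Write
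\[Y=G(F)\backslash G(\Ab_F^\infty)/K^p=\coprod_{i=1}^h\Gamma_i\backslash K_p .\]
The groups $\Gamma_i$ are finite, and trivial if $K_p$ is torsion free.

Choose a smooth affine $\ZZ_p$-model $\mathcal G$ of $\mathrm{Res}_{F/\QQ}G$ with $K_p\subset\mathcal G(\ZZ_p)$, for instance the smoothening of the closure in the automorphism group of a $K_p$-stable lattice. Let $P=\OO[\mathcal G]$. The space of \emph{polynomial forms} is
\[\cA=\bigoplus_iP[1/p]^{\Gamma_i}\subset P[1/p]^h.\]
It is dense in the space of continuous functions on $Y$, for the supremum norm. We give it instead the norm $\|\cdot\|$ defined by the lattice $P^h$.

Let $V_\lambda$ be the irreducible algebraic representation of highest weight $\lambda\in(\ZZ^n)^d$, and put $|\lambda|=\max|\lambda_{\tau,i}|$. Then $\cA_{\Qpbar}=\bigoplus_\lambda S_\lambda\otimes V_\lambda$, where $S_\lambda$ is a space of algebraic modular forms of level $K$. We have $\dim S_\lambda\leq h\dim V_\lambda$, and $\dim V_\lambda\ll N^{D^-}$ for $|\lambda|\leq N$. Implied constants never depend on $N$ or $\lambda$.

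Let $\mathcal H$ be the spherical Hecke algebra over $\OO$ at the places outside $S$ which split in $E$. It acts semisimply on $\cA$. Let $\Sigma$ be the set of its eigensystems, and $\cA_x$ the eigenspace of $x\in\Sigma$. By Proposition \ref{prop:BC}, $x$ has a Galois representation $\rho_x$, which determines its weight. Let $\Sigma_N$ be the set of $x$ whose weight satisfies $|\lambda|\leq N$. We write $\Sigma\cap\XX$ for the set of $x$ such that $\rho_x$ lifts $\rhobar$.

Let $\TT$ be the closure of the image of $\mathcal H$ in $\End_{\OO[[K_p]]}(\OO[[Y]])$. This profinite ring does not depend on $K_p$. Its elements act on $\cA$ through matrices over $\OO[[K_p]]$, where $K_p$ acts on $P$ by left translation. Since $K_p$ acts on each $P/p^j$ through a finite quotient, $\TT\to\End(\cA)$ is continuous for the operator norm. It is injective, so \emph{the operator norm defines the topology of $\TT$}. In particular $\TT$ is a finite product of local rings.

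Moreover $\TT$ is a closed subring of $\prod_{x\in\Sigma}\overline\ZZ_p$. By Chebotarev's theorem, the $\rho_x$ glue to a continuous determinant with values in $\TT$ \cite[Ex.~2.32]{Che14}. We get a surjection from $R$ onto the factor $\TT_{\rhobar}$, which may be zero. We let $R$ act by zero on the other factors.

Choose a surjection $\OO[[z_1,\dots,z_m]]\to R$. There is an integer $C$ with $\|z_i^C\|\leq|p|$ for all $i$. Enlarge $L$ so that it contains an element $a$ with $0<\val a<1/2C$, and set $y_i=z_i/a$. Then $\|y^\alpha\|\to0$, and
\begin{equation}\label{eq:radius}
\val y_i(x)\geq\val\varpi\qquad(x\in\Sigma\cap\XX).
\end{equation}
Thus $\Sigma\cap\XX$ lies in the affinoid $\mathcal U=\{|y_i|\leq1\}$ of $\XX$. Each $\phi\in L\langle y\rangle$ acts on $\cA$ as a norm limit of elements of $\TT[1/p]$. It acts on $\cA_x$ by $\phi(x)$ if $x\in\XX$, and by zero otherwise.

\begin{prop}\label{prop:proportion}
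If $\phi\in L\langle y\rangle$ is non-zero at some point of $\Sigma\cap\XX$, then for large $N$
\[\sum_{x\in\Sigma_N\cap\XX,\ \phi(x)\neq0}\dim\cA_x\gg N^{dn^2}.\]
\end{prop}

\begin{proof}
The group $K_p$ acts on $P/\varpi$ through a finite group. Noether normalization of the ring of invariants gives $u_1,\dots,u_{dn^2}\in P$, invariant modulo $\varpi$, such that $P/\varpi$ is finite over the polynomial ring $k[u]$. As $P/\varpi$ is reduced and equidimensional, it is torsion free over $k[u]$. Every monomial $Q$ in the $u_i^{p^j}$ is $K_p$-invariant modulo $\varpi^{j+1}$.

Let $\mathbf e:P[1/p]^h\to\cA$ be the average over the $\Gamma_i$. Choose $\varphi\in\cA$ with $\|\phi\varphi\|=1$, and then $t\in\TT[1/p]$ with $\|\phi-t\|\,\|\mathbf e\|\,\|\varphi\|<1$. The operator $t\mathbf e$ is a matrix over $\OO[[K_p]][1/p]$. Hence, for one large $j$ and all $Q$,
\[\phi\,\mathbf e(Q\varphi)\equiv t\mathbf e(Q\varphi)\equiv Q\,t\varphi\equiv Q\,\phi\varphi\pmod{\varpi P^h}.\]
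By torsion-freeness, the vectors $\phi\,\mathbf e(Q\varphi)$ are linearly independent. The filtration of $P[1/p]$ by $|\lambda|$ is multiplicative, so $\gg N^{dn^2}$ of them have weights at most $N$. The sum in the statement is the rank of $\phi$ on the forms of weights at most $N$.
\end{proof}

\section{Automorphic forms and big image}\label{sect:image}

\begin{defin}
An eigensystem $x\in\Sigma$ is \emph{good} if $\rho_x$ is irreducible on $G_{E(\zeta_{p^\infty})}$.
\end{defin}

\begin{prop}\label{prop:good}
The sum of $\dim\cA_x$ over the $x\in\Sigma_N$ which are not good is $o(N^{dn^2})$.
\end{prop}

\begin{proof}
Shrinking $K_p$ enlarges $\cA$, so we may assume that the $\Gamma_i$ are trivial. Let $E'/E$ be the maximal subextension of $E(\zeta_{p^\infty})$ of exponent dividing $n$. It is finite. The commutant of $\rho_x(G_{E(\zeta_{p^\infty})})$ is a sum of characters of $\Gal(E(\zeta_{p^\infty})/E)$. If $\rho_x$ is irreducible, these are self-twists of $\rho_x$, so their order divides $n$. Hence, if $x$ is not good, $\rho_x|_{G_{E'}}$ has a subrepresentation $\rho'$ of some dimension $0<r<n$.

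There is an open normal subgroup of $G_{E,S}$ on which the $\TT$-valued characteristic polynomial is within $|p|^{2n}$ of $(X-1)^n$ in operator norm. Let $m_0$ be its index. For all $x$ and $g$, the eigenvalues of $\rho_x(g)^{m_0}$ lie in the torsion free group $1+p^2\overline\ZZ_p$. So do the values of the character
\[\psi=(\det\rho')^{nm_0}(\det\rho_x)^{-rm_0}\]
of $G_{E'}$. A Hodge--Tate character of $G_{E'}$ with zero weights has finite order. Therefore $\psi$ is determined by its Hodge--Tate weights. For a given weight $\lambda$, this leaves at most $2^{n[E':\QQ]}$ possibilities for $\psi$.

Fix a place $v_0\notin S$ of $F$ which splits completely in $E'$. Let $\Omega$ be the compact space of Satake parameters of unitary spherical representations of $\GL_n(F_{v_0})$, modulo scalars. For $\xi\in\CC$ let $\Omega_\xi$ be the closed set of $(\alpha_i)\in\Omega$ such that
\[\Bigl(\prod_{i\in I}\alpha_i\Bigr)^{nm_0}\Bigl(\prod_{i=1}^n\alpha_i\Bigr)^{-|I|m_0}=\xi\quad\text{for some }\emptyset\neq I\subsetneq\{1,\dots,n\}.\]
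In each weight, the parameters of the forms which are not good lie in a bounded number of sets $\Omega_\xi$.

Let $\mu_\lambda$ be the probability measure on $\Omega$ which counts the eigenforms of $S_\lambda$. We recall the standard equidistribution argument (compare \cite{Se97}). The Hecke operators $K_{v_0}gK_{v_0}$ with $\det g$ a unit span a dense subalgebra of $C(\Omega)$. The trace of such an operator on $S_\lambda$ is a finite sum of terms $\tr(\gamma|V_\lambda)$, with $\gamma\in G(F)$ independent of $\lambda$. If $\gamma$ is central, it lies in $K$, so $\gamma=1$. Otherwise $\tr(\gamma|V_\lambda)/\dim V_\lambda\to0$ as the distance from $\lambda$ to the walls tends to infinity \cite[Cor.~1.12]{CC}. Thus $\mu_\lambda$ tends to the Plancherel measure $\mu$.

The measure $\mu$ is absolutely continuous on the tempered locus, so $\mu(\Omega_\xi)=0$ for all $\xi$. It follows that $\sup_\xi\mu_\lambda(\Omega_\xi)\to0$. Otherwise we could find $\xi_j\to\xi$ with $\mu_{\lambda_j}(\Omega_{\xi_j})\geq c>0$, and every closed neighborhood of $\Omega_\xi$ would have $\mu$-measure at least $c$.

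Finally, the forms with $|\lambda|\leq N$ span a space of dimension $O(N^{dn^2})$, to which the weights at bounded distance from a wall contribute $O(N^{dn^2-1})$.
\end{proof}

\section{Counting automorphic points}\label{sect:count}

Let $\Xi_N$ be the set of $x\in\Sigma_N$ which come from a RACSDC representation $\Pi_x$. We impose no condition on the reduction of $\rho_x$. This set contains the good elements of $\Sigma_N$, and $r=|\Xi_N|\ll N^D$.

The spaces $S_\lambda$ and their Hecke operators are all defined over one number field $L_0$ splitting $G$. Conjugates of RACSDC representations under $\mathrm{Aut}(\CC)$ are RACSDC \cite[Thm.~3.13]{Cl}. Hence $\Gal(\overline\QQ/L_0)$ permutes $\Xi_N$, compatibly with the characteristic polynomials of Frobenius elements.

Let $\mu=(\mu_w)$ be a family of partitions with at most $n$ parts, almost all empty, indexed by the finite places $w$ of $E$ not above $S$. Write $q_w$ for the norm of $w$ and $s_{\mu_w}$ for the Schur polynomial. Put
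\[\|\mu\|=\prod_wq_w^{|\mu_w|},\qquad a_\mu(x)=\|\mu\|^{N+n}\prod_ws_{\mu_w}(\rho_x(\Frob_w)).\]
On $\Sigma\cap\XX$, the function $a_\mu$ is given by an element of $R$.

\begin{lemma}\label{lem:det}
For $N\geq2$ there are $\mu_1,\dots,\mu_r$ such that $(a_{\mu_i}(x))_{i,\,x\in\Xi_N}$ is a matrix of algebraic integers whose determinant $\Delta$ is non-zero and satisfies $\val\Delta\ll N^{D+1}\log N$.
\end{lemma}

\begin{proof}
Write $a_\mu(x)=\|\mu\|^{N+n+(n-1)/2}s_\mu(x)$, where $s_\mu(x)$ is formed with the Satake parameters of $\Pi_x$. These have absolute value $1$, so Cauchy's identity gives
\[L^S(s,\Pi_x\times\Pi_{x'}^\vee)=\sum_\mu s_\mu(x)\overline{s_\mu(x')}\,\|\mu\|^{-s}.\]
Let $x\neq x'$. Since both representations are conjugate self-dual, they do not differ by a twist $|\cdot|^{it}$. By Rankin--Selberg theory \cite{Cog}, this function is then entire and polynomially bounded in vertical strips. The finite conductors are bounded by Proposition \ref{prop:BC}, and the archimedean parameters are $O(N)$. The functional equation and the Euler product at $\mathrm{Re}\,s=3/2$ therefore give a bound $O((N+|s|)^B)$ on $\mathrm{Re}\,s=-1/2$, with $B$ constant.

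Fix a smooth function $W\geq0$ supported in $[1/2,2]$ with $W(1)=1$, and let $T$ be a power of $q_{w_0}^n$ for a fixed place $w_0$. Consider the matrix
\[\Bigl(\sum_\mu W(\|\mu\|/T)\,s_\mu(x)\overline{s_\mu(x')}\Bigr)_{x,x'\in\Xi_N}.\]
By Mellin inversion its off-diagonal entries are $O(N^BT^{-1/2})$. Its diagonal entries are at least $1$, as one sees from the term where $s_\mu$ is a power of the determinant at $w_0$. So it is invertible for some $T\leq N^{O(1)}$. We can thus choose the $\mu_i$ with $\Delta\neq0$ and $\|\mu_i\|\leq N^{O(1)}$.

Let $\alpha$ be an eigenvalue of $\rho_x(\Frob_w)$, and $\ell$ the residue characteristic of $w$. By compatibility, $\alpha$ is a unit away from $\ell$. At each place above $\ell$ it is a Frobenius eigenvalue of a crystalline representation with Hodge--Tate weights in $[-N-n,N+n]$. By weak admissibility, $q_w^{N+n}\alpha$ is an algebraic integer. Hence so is $a_\mu(x)$.

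All conjugates of $\alpha$ have absolute value $q_w^{(n-1)/2}$, and $s_{\mu_w}(1,\dots,1)\leq n^{|\mu_w|}$. So the conjugates of $a_\mu(x)$ are at most $\|\mu\|^{N+3n}$, and those of $\Delta$ are at most $r!\,N^{O(rN)}$. Finally $\Gal(\overline\QQ/L_0)$ permutes the columns, so $\Delta^2$ is a non-zero integer of the fixed field $L_0$. Taking its norm to $\QQ$ gives $\val\Delta\ll rN\log N$.
\end{proof}

\begin{theor}\label{thr:level}
The Zariski closure $\XX(K)$ of $\Sigma\cap\XX$ is a union of irreducible components of $\XX$ of dimension $D$. The good points are dense in it, and are smooth points of $\XX$. Moreover $\XX(K)$ is the zero locus of $\ker(R\to\TT_{\rhobar})$, so it does not depend on $K_p$.
\end{theor}

\begin{proof}
Let $\mathcal Z$ be an irreducible component of the Zariski closure of $\Sigma\cap\XX$ in the affinoid $\mathcal U$. Let $\phi\in L\langle y\rangle$ vanish on the other components but not on $\mathcal Z$. By Propositions \ref{prop:proportion} and \ref{prop:good}, the good $x\in\Sigma_N\cap\XX$ with $\phi(x)\neq0$ satisfy $\sum\dim\cA_x\gg N^{dn^2}$. As $\phi$ is arbitrary, the good points are dense in $\mathcal Z$. For good $x$, Proposition \ref{prop:BC} gives $\dim\cA_x\ll N^{D^-}$. So the number $r_1$ of points of $\Xi_N$ on $\mathcal Z$ satisfies $r_1\gg N^D$.

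Suppose that $\dim\mathcal Z\leq D-1$. Let $B$ be the image of $\OO\langle y\rangle$ in $\OO(\mathcal Z)$, and let $\mathfrak n=(\varpi,y)B$. The ring $B$ is $\OO$-flat, so $\dim B/\varpi=\dim\mathcal Z$. By the Hilbert--Samuel theorem and Nakayama's lemma, the $\OO$-module $B/\mathfrak n^j$ is generated by $O(j^{D-1})$ elements. We can therefore choose $j\gg N^{D/(D-1)}$ for which it has at most $r_1/2$ generators.

The ring $R$ maps to $B$. By \eqref{eq:radius}, each of our $r_1$ points sends $\mathfrak n^j$ into $\varpi^j\overline\ZZ_p$. Consider the corresponding $r\times r_1$ block of the matrix of Lemma \ref{lem:det}. Modulo $\varpi^j$, its rows are integral combinations of at most $r_1/2$ fixed rows. After column operations in $\GL_{r_1}(\overline\ZZ_p)$, at least $r_1/2$ columns are divisible by $\varpi^j$. Hence $\val\Delta\gg N^{D+D/(D-1)}$, which contradicts Lemma \ref{lem:det} for large $N$.

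Thus $\dim\mathcal Z\geq D$. By Proposition \ref{prop:tangent}, $\XX$ is smooth of dimension $D$ at each good point of $\mathcal Z$, and coincides with $\mathcal Z$ near it. So the irreducible component of $\XX$ containing $\mathcal Z$ has dimension $D$, and $\mathcal Z$ is Zariski dense in it \cite[Lem.~2.2.3]{Con}. This proves the first two claims.

Being a union of components, $\XX(K)$ is the zero locus of the elements of $R$ which vanish on it. These are the elements vanishing on $\Sigma\cap\XX$, that is, the kernel of $R\to\TT_{\rhobar}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thr:A}]
Take $G$ as in Proposition \ref{prop:descent}. Every automorphic point lies in some $\XX(K)$. Conversely good points are automorphic and dense in $\XX(K)$. So the closure of the automorphic points is $\bigcup_K\XX(K)$, a finite union of components of dimension $D$.

Outside the excluded case, $G$ is quasi-split at all finite places. Without changing $\XX(K)$, we may then take $K_v$ hyperspecial at each $v\mid p$ unramified in $E$. The good points of such a level are crystalline at these places.
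\end{proof}

\section{Global and local deformation rings}\label{sect:global}

We now assume Hypothesis \ref{hyp}. By the sign theorem \cite{BC}, $\rhobar$ extends to an odd homomorphism $\bar r$ from $G_{F,S}$ to the group $\mathcal G_n$ of \cite{CHT}. The ring $R$ is its deformation ring with fixed multiplier. It has a presentation over $\OO$ with at least $D$ more variables than relations \cite[Prop.~5.7 and 5.9]{HS}.

For $v\in S$ let $R_v$ be the lifting ring of $\bar r|_{G_{F_v}}$, with fixed multiplier and no other condition. We enlarge $\OO$ so that its components are geometrically irreducible. It is an $\OO$-flat complete intersection. Its relative dimension is $n^2$ if $v\nmid p$ \cite[Thm.~4.1]{DHKM}, and $n^2(1+[F_v:\QQ_p])$ if $v\mid p$ \cite[Thm.~1.1 and \S1.2]{PQ}. For $v\mid p$, let $\mu_v$ be the $p$-power torsion of $U(1)(F_v)\subset(E\otimes F_v)^\times$. Two lifts of characteristic zero lie on the same component exactly when their determinants agree on $\mu_v$ \cite[Thm.~1.2 and \S1.2]{PQ}; for split $v$ this is due to \cite{BIP}.

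\begin{lemma}\label{lem:components}
Choose a component $\mathcal C_v$ of $\Spec R_v$ for each $v\in S$. There is an automorphic point of $\XX$ whose restriction at each $v$ lies on $\mathcal C_v$ and on no other component.
\end{lemma}

\begin{proof}
At an automorphic point the local groups $H^2$ vanish, as in Proposition \ref{prop:tangent}. So the point lies on a single component of each $R_v$.

We first arrange the components at the places $v\nmid p$. There is nothing to do in case (b). In case (a) we use the Khare--Wintenberger argument as in \cite[\S5]{BG}. For $v\nmid p$, choose a point $r_v$ of $\mathcal C_v$ which stays smooth after every finite extension \cite[Thm.~3.3.2]{BG}. For $v\mid p$, let $r_v$ be the lift given by $\Pi_0$. Let $R'$ be the quotient of $R$ defined by $\mathcal C_v$ for $v\nmid p$, and by the potentially crystalline component of $r_v$ for $v\mid p$. Then $\dim R'\geq1$ \cite[Cor.~5.1.1]{BG}.

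Choose a solvable totally real extension $F_1/F$, linearly disjoint from the field cut out by $\bar r$ and $\zeta_p$, over which the places above $S$ split in $EF_1$ and the $r_v$ with $v\mid p$ become crystalline. By \cite[Thm.~A.4.1]{BLGG}, $\rhobar|_{G_{EF_1}}$ has an automorphic lift, unramified outside $S$, lying on the same local components as the restrictions of the $r_v$. The finiteness theorem \cite[Thm.~10.1]{Th12} and \cite[Lem.~1.2.3]{BLGGT} show that $R'$ is finite over $\OO$. So $R'$ has a $\Qpbar$-point. This point is automorphic over $EF_1$ by \cite[Thm.~7.1]{Th12}, hence over $E$ by solvable descent \cite[Lem.~2.2.2]{BLGGT}.

We adjust the components at $p$ by a twist. Since $\zeta_p\notin E$, the group $\prod_{v\mid p}\mu_v$ injects into the quotient of $U(1)(F)\backslash U(1)(\Ab_F^\infty)$ by the maximal compact subgroup away from $p$. Every character of $\prod\mu_v$ therefore extends to a character $\eta_0$ of this quotient, of $p$-power order. The Hecke character $\eta(a)=\eta_0(a/a^c)$ is conjugate self-dual, residually trivial and unramified outside $p$. At $v\nmid p$, twisting by $\eta$ preserves components: $\eta$ is trivial there if $v$ is not split, and unramified if $v$ is split. On $\prod\mu_v$ it multiplies the determinant by $\eta_0^{2n}$. As $p\nmid2n$, we reach all components.
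\end{proof}

Take $G$ as in Proposition \ref{prop:descent}. Its components at $p$ are of the kinds allowed in section \ref{sect:local}. Choose $K^p$ so that $\XX(K)$ contains all automorphic points, and $K_p$ as in section \ref{sect:local}. Let $M$ be the summand of $\OO[[Y]]$ cut out by $\TT_{\rhobar}$. It is finite free over $\Lambda$.

\begin{prop}\label{prop:fiber}
The module $M/\mathfrak m_RM$ has dimension at most $D^-$.
\end{prop}

\begin{proof}
We check the hypothesis of Theorem \ref{thr:GK}, with $\tau_i=z_i$, following \cite{DPS}. A central element $C$ of $U(\fg\otimes L)$ acts on $\cA_x$ by a fixed polynomial in the Hodge--Tate weights of $\rho_x$, symmetric at each embedding. The coefficients of the Sen polynomials of the universal deformation are analytic functions on $\XX$ \cite{BeCo}. So $C$ acts on $\cA_x$ by $\phi(x)$ for some $\phi\in\OO(\XX)$. Lift $\phi$ to the open unit polydisc with coordinates $z_i$.

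The two operators $C$ and $\phi(z)$ on $\mathcal D(K_p,L)\otimes M$ agree when paired with polynomial forms. Polynomials are dense among locally analytic functions on $K_p$, since a finite disjoint union of small closed balls of equal radius is a Weierstrass domain. So the operators are equal.
\end{proof}

We now apply Taylor--Wiles patching. Adequacy and $\zeta_p\notin E$ provide an integer $q$ and, for every $j$, a set $Q_j$ of $q$ Taylor--Wiles places of level $j$, split in $E$, which kill the dual Selmer group (\cite[Prop.~4.4]{Th12}, \cite[Prop.~7.1]{Th17}). The corresponding deformation ring, framed at $S$, is a quotient of
\[R_\infty=\Bigl(\widehat{\bigotimes}_{v\in S}R_v\Bigr)[[x_1,\dots,x_{q-D^-}]].\]
As we impose no condition at $S$, neither the choice of $Q_j$ nor the count of generators depends on how the places of $S$ decompose in $E$ (see \cite[\S4]{BG}). Let $\Delta_j$ be the group of diamond operators at $Q_j$. The modules at level $Q_j$ are finite free over $\Lambda[\Delta_j]$, with $\Delta_j$-coinvariants $M$ \cite[proof of Thm.~6.8]{Th12}. Patching them as in \cite[\S2]{CEGGPS} or \cite[\S3]{GN} gives:
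\begin{itemize}
\item a power series ring $S_\infty$ over $\OO$ in $q+n^2|S|$ variables, with augmentation ideal $\mathfrak a$, a local map $S_\infty\to R_\infty$, and a surjection $R_\infty/\mathfrak a\to R$ compatible with the $R_v$;
\item a finite free $S_\infty[[K_p]]$-module $M_\infty$, with a commuting action of the $S_\infty$-algebra $R_\infty$, and an $R_\infty$-linear isomorphism $M_\infty/\mathfrak a\simeq M$.
\end{itemize}
The ring $R_\infty$ is $\OO$-flat and equidimensional of dimension $\dim S_\infty+D$. Its components correspond to the tuples $(\mathcal C_v)_{v\in S}$.

\begin{proof}[Proof of Theorem \ref{thr:B}]
Choose a power series ring $R_0\subset R_\infty$ over $\OO$, over which $R_\infty$ is finite. The module $M_\infty/\mathfrak m_{R_0}M_\infty$ has a finite filtration by quotients of $M/\mathfrak m_RM$. By Proposition \ref{prop:fiber}, its grade over $S_\infty[[K_p]]$ is at least
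\[\dim S_\infty+dn^2-D^-=\dim R_0.\]
For a free $S_\infty[[K_p]]$-module and a regular ring $R_0$, this inequality implies flatness over $R_0$, by the miracle flatness theorem \cite[Prop.~A.30]{GN}. Being compact and flat, $M_\infty$ is a product of copies of $R_0$.

The ring $R_\infty$ may be singular, so we do not seek flatness over it. We argue instead as for Hochster's solid modules \cite{Hoc}. Each $R_0$-linear form $\ell$ on $M_\infty$ gives an $R_\infty$-linear map
\[M_\infty\longrightarrow\Hom_{R_0}(R_\infty,R_0),\qquad m\longmapsto(a\mapsto\ell(am)),\]
and these maps separate the elements of $M_\infty$. The image of $M_\infty$ under finitely many of them is finitely generated, and its annihilator is $R_0$-saturated in $R_\infty$. Saturated submodules satisfy the descending chain condition. Hence $M_\infty$ has a finitely generated, $R_0$-torsion free quotient $M'$ with the same annihilator as $M_\infty$.

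The support of $M'$ is a union of components of $\Spec R_\infty$. It contains $\Spec\TT_{\rhobar}$, since the annihilator of $M_\infty$ kills $M$. So it contains all automorphic points, and by Lemma \ref{lem:components} it is all of $\Spec R_\infty$. By Nakayama's lemma, the support of $M'/\mathfrak aM'$ contains $\Spec R$. But $M'/\mathfrak aM'$ is a quotient of $M$. Therefore the kernel of $R\to\TT_{\rhobar}$ is nilpotent, and $\XX(K)=\XX$ by Theorem \ref{thr:level}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RT}]
We have shown that $R^{\mathrm{red}}=\TT_{\rhobar}$. This ring is $\OO$-flat of dimension $1+D$. The presentation of $R$ then shows that $R$ is a complete intersection, so it has no embedded prime. Every component of $\XX$ has a smooth point, so $R$ is generically reduced. Hence $R$ is reduced and equal to $\TT_{\rhobar}$.
\end{proof}

\appendix
\section{Unitary groups, base change and supersingular points}

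We use the comparison of trace formulas of \cite{Lab} when $d\geq2$. For $F=\QQ$, and for the quasi-split group, we use \cite{Mok} and \cite{KMSW}; for the results assumed in these works see \cite{AGIKMS,HD}.

\begin{prop}\label{prop:BC}
Let $G$, $K$ and $\Sigma$ be as in section \ref{sect:forms}, and let $x\in\Sigma$ have weight $\lambda$.
\begin{enumerate}
\item There is a semisimple polarized representation $\rho_x$ of $G_{E,S}$ attached to $x$. Up to the standard normalization, its Hodge--Tate weights are the infinitesimal character of $V_\lambda$. They are at most $|\lambda|+n$ in absolute value.
\item If $\rho_x$ is irreducible, then $x$ comes from a RACSDC representation $\Pi_x$, unramified wherever $K$ is hyperspecial.
\item For the $x$ which come from a RACSDC representation $\Pi_x$, the multiplicity of $x$ in $S_\lambda$ and the conductor of $\Pi_x$ are bounded in terms of $G$ and $K$.
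\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Cor.~5.3]{Lab}, $x$ has a base change which is an isobaric sum of discrete conjugate self-dual representations, compatible at infinity and at the unramified places. This gives (1) and (2), as in \cite[Appendix A]{HS}.

For (3), apply the identity of \cite[Thm.~5.1]{Lab} to a test function with finite part $1_K$, and separate Hecke eigensystems. Proper endoscopic groups contribute only non-cuspidal ones. So the multiplicity of $x$ equals $|\tr(\Pi_x^\infty(\tilde f)\circ I)|$ up to a constant factor. Here $I$ is a unitary intertwining operator, and $\tilde f$ is a transfer of $1_K$ which does not depend on $x$ or $\lambda$. Let $\tilde f$ be bi-invariant under a compact open subgroup $\tilde K$. The multiplicity is then $O(\dim(\Pi_x^\infty)^{\tilde K})$, which is bounded by Bernstein's uniform admissibility theorem \cite{Ber}. As the multiplicity is non-zero, $\Pi_x$ has $\tilde K$-fixed vectors. This bounds its conductor.
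\end{proof}

\begin{prop}\label{prop:descent}
There is a group $G$ as in section \ref{sect:forms}, attached to an algebra of index at most $2$, such that every automorphic point of $\XX$ factors through $\TT_{\rhobar}$ for some $K^p$. Unless $n\equiv2\pmod4$ and $d$ is odd, $G$ can be taken quasi-split at all finite places.
\end{prop}

\begin{proof}
Let $\Pi$ be RACSDC and unramified outside $S$, with eigensystem $x$. Let $U$ be the unitary group of a hermitian space, quasi-split at all finite places. Then $\Pi$ descends to a discrete representation of $U$ which is spherical outside $S$, with any prescribed member of the discrete series packet at infinity (\cite[Thm.~5.4]{Lab}, \cite[Thm.~2.5.2]{Mok}, \cite[Thm.~1.7.1]{KMSW}). Outside the excluded case there is a definite such $U$, and we take $G=U$.

Now let $n=2m$. Give $V=(E\otimes\QQ^2)^m$ the alternating form built from $\Tr_{E/\QQ}(ab^c)$ and the determinant on $\QQ^2$. Its unitary group $U$ is quasi-split. The descent of $\Pi$ with holomorphic discrete series at infinity is cuspidal \cite{Wal}. It gives a non-zero vector-valued holomorphic cusp form $\varphi$, with eigensystem $x$, on
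\[\mathrm{Sh}=U(F)\backslash\bigl(\mathfrak D\times U(\Ab_F^\infty)\bigr)/K^pK(p^a).\]
Here $\mathfrak D$ is the symmetric domain and $K(p^a)$ is a principal congruence subgroup at $p$.

Let $\mathcal E_0$ be a supersingular elliptic curve over $\overline\FF_p$, and let $\mathbb B=\End(\mathcal E_0)\otimes\QQ$. Polarize $A_0=(\OO_E\otimes\mathcal E_0)^m$ by the same trace form. Let $G$ be the unitary group of $\End_{\OO_E}(A_0)\otimes\QQ=M_m(E\otimes\mathbb B)$ for the Rosati involution. It is compact at infinity. Tate modules identify it with $U$ away from $p$ and $\infty$.

Over the integers $\OO'$ of a large finite extension of $W(\overline\FF_p)[1/p]$, consider the moduli stack $\mathcal M$ of the following data: an abelian scheme $A$ up to prime-to-$p$ isogeny, with $\OO_E$-action; a compatible polarization whose degree has the same $p$-part as that of $A_0$; a $K^p$-level structure $\eta^p$; and an arbitrary homomorphism $\eta_p:(\ZZ/p^a)^{2nd}\to A[p^a]$. It is a separated Deligne--Mumford stack of finite type, and we need no flatness. The variety $\mathrm{Sh}$ is open and closed in its geometric generic fiber, and stable under the Hecke correspondences prime to $p$.

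A lift of $\mathcal E_0$ gives a point of $\mathrm{Sh}$ with reduction $A_0$. By weak approximation for $U$ at $p$, its prime-to-$p$ translates meet every connected component of $\mathrm{Sh}$. Having a given reduction is a $p$-adically open condition. So, enlarging $\OO'$, there is a point $(A,\eta^p,\eta_p)\in\mathcal M(\OO')$ in $\mathrm{Sh}$, with reduction $A_0$, at which $\varphi$ does not vanish.

Let $\mathcal M'\to\mathcal M$ classify the $\OO_E$-linear isomorphisms between the invariant differentials and those of this fixed $A$. Extended by zero, $\varphi$ is a vector-valued regular function on the generic fiber of $\mathcal M'$. After multiplication by a power of $p$, it extends to $\mathcal M'$. A suitable coordinate $\Phi(g)$ of $\varphi(A,\eta^pg,\eta_p,\mathrm{id})$ is then an $\OO'$-valued function on $U(\Ab_F^{p,\infty})/K^p$, with eigensystem $x$ and $\Phi(1)\neq0$. We identify $U(\Ab_F^{p,\infty})$ with $G(\Ab_F^{p,\infty})$ by means of $\eta^p$. Changing $\eta^p$ only conjugates $K^p$.

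Fix $j$, and let $A_j$ be the reduction of $A$ modulo $p^j$. By Drinfeld's rigidity lemma \cite[Lem.~1.1.3]{Katz}, $\End(A_j)$ injects into $\End(A_0)$ and contains $p^l\End(A_0)$ for some $l$. Hence every $\gamma$ in $G(F)$ which lies in a small enough $K_p$ lifts to an element of $1+p^{j+a}\End(A_j)\otimes\ZZ_{(p)}$. This is a prime-to-$p$ quasi-isogeny. It respects the $\OO_E$-action and the polarization, and acts trivially on $A_j[p^a]$ and on differentials. Thus $\Phi(\gamma g)\equiv\Phi(g)\pmod{p^j}$.

So $\Phi$ modulo $p^j$ defines an eigenfunction on the finite set $G(F)\backslash G(\Ab_F^\infty)/K^pK_p$. If $t\in\mathcal H$ is close enough to $0$ in $\TT$, it follows that $x(t)\Phi(1)\equiv0\pmod{p^j}$. As $j$ is arbitrary, $x$ extends continuously to $\TT$. By Chebotarev's theorem the resulting determinant is that of $\rho_\Pi$.
\end{proof}

\end{document}
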